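\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Autz}{\Aut^{\circ}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Gm}{\mathbb{G}_m}
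\newcommand{\SSS}{\mathbb{S}^1}
\newcommand{\Res}{\mathfrak{R}_{\C/\R}}
\newcommand{\Sph}{\mathfrak{S}}
\newcommand{\Ume}{\mathfrak{U}}
\newcommand{\Eu}{\mathfrak{e}}
\newcommand{\pt}{\mathsf{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Connected algebraic subgroups of the real space Cremona group]{Maximal connected algebraic subgroups of the real space Cremona group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the maximal connected algebraic subgroups of $\Bir(\P^3_\R)$. They are the groups that Terpereau and Zimmermann obtained from rational real forms of Umemura's Mori fiber spaces, together with the members of three explicit families acting with a dense orbit. Infinitely many of the latter have a complexification that is not maximal. Every connected algebraic subgroup lies in a maximal one, and no torus is maximal. The hardest case is that of the circle, for which we use quantum cohomology and intermediate Jacobian torsors.
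\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{What is known}
A connected algebraic subgroup of the Cremona group $\Bir(\P^n_k)$, taken up to conjugacy, is the same thing as a faithful action of a connected linear algebraic group on a $k$-rational $n$-fold, taken up to birational equivalence. For $n=2$ and $k=\C$, the maximal ones were found by Enriques. Over $\R$ one more group appears: every connected algebraic subgroup of $\Bir(\P^2_\R)$ acts regularly on $\P^2_\R$, on a Hirzebruch surface $\F_a$, or on the sphere $\Sph:=\Res(\P^1_\C)$; see \cite{RZ} and \cite[Corollary 1.5]{TZ}.

In dimension three, the complex classification is due to Umemura and Mukai--Umemura. Most of it was reproved with the Minimal Model Program (MMP) by Blanc--Fanelli--Terpereau.

\begin{theorem}[\cite{Ume,MU,BFT}]\label{th:Ume}
There is an explicit list $\Ume$ of rational complex Mori fiber spaces with the following properties. Every connected algebraic subgroup of $\Bir(\P^3_\C)$ is conjugate to a subgroup of $\Autz(Z)$ for some $Z\in\Ume$, and all these groups $\Autz(Z)$ are maximal.
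\end{theorem}

The list is reproduced in \cite[Theorem 1.1 and Remark 1.2]{TZ}. The members that we need by name are:
\begin{itemize}
\item $\P^3$, the smooth quadric $Q_3$, the quintic del Pezzo threefold $Y_5$ and the Mukai--Umemura threefold $X_{12}^{\mathrm{MU}}$;
\item the flag variety $\mathcal S_1$ of $\P^2$, and the Schwarzenberger bundles $\mathcal S_b\to\P^2$ with $b\geq3$;
\item the bundles $\P(\O\oplus\O(b,b))$ with $b\geq0$, and $\P(\O\oplus\O(b,-b))$ with $b\geq2$, over $\P^1\times\P^1$;
\item the quadric fibrations $\mathcal Q_g=\{x_0^2-x_1x_2=g(u_0,u_1)x_3^2\}$, with $g$ squarefree of even degree at least $4$.
\end{itemize}

Terpereau and Zimmermann \cite{TZ} studied the real forms of the members of $\Ume$. Each rational real form $Z$ gives a maximal connected algebraic subgroup $\Autz(Z)$ of $\Bir(\P^3_\R)$ \cite[Corollary 1.13]{TZ}. Their stated goal is to find all the maximal ones. They ask in particular whether the complexification of a maximal subgroup can fail to be maximal \cite[Remark 1.14]{TZ}, and whether a torus can be maximal \cite[Remark 2.19]{TZ}.

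\subsection{What we do}
We complete the classification and answer both questions in dimension three.

For groups other than the circle $\SSS$, we study the orbits of a well-chosen normal subgroup and then use Galois descent. This leads to some real forms of homogeneous spaces $\SL_2/\Gamma$ that cannot be compactified in a real form of a member of $\Ume$. Real structures on $\SL_2/\Gamma$ and on its minimal completions were studied in \cite{MJT,Mou}; we derive directly the little that we need.

The circle cannot be handled by group theory. A threefold with a circle action is birational to a conic bundle
\[
x^2+y^2=f
\]
over a surface, where $f$ is an arbitrary function. Over a geometrically rational surface, all these actions become birationally linear over $\C$, so the complex classification says nothing about them. One has to use the hypothesis that the threefold is rational over $\R$. These conic bundles were studied by Benoist--Wittenberg \cite{BW20} with intermediate Jacobians, and by Benoist--Pirutka \cite{BP} with birational rigidity, but neither method reaches all functions $f$.

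We use the theory of atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}, which rests on Iritani's blow-up formula \cite{Iri}. Two ideas are borrowed. The first, from an example in the introduction of \cite{KKPY}, is to compare the rank of an atom with its number of Galois-invariant classes. The second, from the proof of Shokurov's conjecture by Cavenaghi--Katzarkov--Pomerleano--Zhang \cite{CKPZ}, is to split the quantum cohomology of a conic bundle using vertical curves, and to show that one factor cannot split further when an adjoint divisor is nef. The theorem of \cite{CKPZ} does not apply here, since our threefolds are rational over $\C$. We have to follow the anti-invariant classes, allow singular base surfaces, and treat the cases where the adjoint divisor is not nef. One of these cases escapes this method and is settled by an intermediate Jacobian torsor \cite{BW23}.

\subsection{Statement of our main results}
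Let $\Lambda$ be $\PGL_{2,\R}$ or $\SO_{3,\R}$, and let $\Gamma\subset\Lambda$ be a finite algebraic subgroup. We say that $\Lambda/\Gamma$ is \emph{twisted} if complex conjugation acts nontrivially on the finite group $\Pic((\Lambda/\Gamma)_\C)$.

\begin{definition}\label{def:exc}
The \emph{exceptional} actions are the following.
\begin{enumerate}
\item[(D)] $\Lambda$ acts on the twisted space $\Lambda/\Gamma$, where $\Gamma(\C)$ is dihedral of order $2n$ with $n\geq3$. Here $\Lambda=\PGL_{2,\R}$, or else $\Lambda=\SO_{3,\R}$ and $n$ is odd.
\item[(T)] $\Lambda$ acts on the twisted space $\Lambda/\Gamma$, where $\Gamma(\C)$ is tetrahedral. Here $\Lambda=\PGL_{2,\R}$ or $\SO_{3,\R}$.
\item[(U)] $\mathrm U(\eta)/C_p$ acts on $\{\eta=1\}/C_p$. Here $\eta$ is one of the Hermitian forms $|z|^2\pm|w|^2$ on $\Res(\A^2_\C)$, the integer $p\geq3$ is odd, and $C_p\subset\SSS$ is the group of scalars of order $p$.
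\end{enumerate}
\end{definition}

The twisted spaces in (D) and (T) exist and are unique (Lemma \ref{lem:twisted}). All these threefolds are rational (Proposition \ref{prop:rational}).

\begin{theorem}[see Section \ref{sec:proofs} for the proof]\label{th:main}
Every connected algebraic subgroup of $\Bir(\P^3_\R)$ is contained in a maximal one. Up to conjugacy, the maximal ones are exactly
\begin{enumerate}[$(i)$]
\item the groups $\Autz(Z)$, where $Z$ is a rational real form of a member of $\Ume$; and
\item the groups given by the exceptional actions.
\end{enumerate}
The groups in $(ii)$ are pairwise non-conjugate, and none is conjugate to a group in $(i)$.
\end{theorem}

\begin{corollary}[see Section \ref{sec:proofs} for the proof]\label{cor:main}\leavevmode
\begin{enumerate}[$(i)$]
\item A maximal connected algebraic subgroup of $\Bir(\P^3_\R)$ has a non-maximal complexification if and only if it is of type {\rm (U)}, of type {\rm (T)}, or of type {\rm (D)} with $n=3$.
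\item No solvable group, and in particular no torus, is a maximal connected algebraic subgroup of $\Bir(\P^3_\R)$.
\end{enumerate}
\end{corollary}

The main step is the following statement, in which rationality forces extra symmetry.

\begin{theorem}[see Section \ref{sec:proofs} for the proof]\label{th:circle}
Every faithful action of $\SSS$ on a rational real threefold extends to a faithful birational action of a connected algebraic group of dimension at least $2$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The forms in Theorem \ref{th:main}$(i)$ and the links between them are described in \cite[Theorems 1.7, 1.9, 1.11 and 1.15]{TZ}. That description leaves open the rationality of some forms $x^2+y^2+z^2=g(t)$ of $\mathcal Q_g$. We do not decide this question, and our proofs do not depend on its answer.
\item The preprints \cite{Iri,KKPY} are used only through Theorem \ref{th:atoms}, and only for the circle.
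\end{itemize}
\end{remark}

\section{Preliminaries}

\subsection{Notation}\label{ss:notation}
Varieties, groups and maps are defined over $\R$ unless we say otherwise, and $\sigma$ denotes complex conjugation. An \emph{action} $(G,X)$ is a faithful birational action of a connected linear algebraic group $G$ on a rational real threefold $X$. We replace $X$ freely by birational models, on which $G$ may be assumed to act regularly. The real points of $X$ are Zariski dense.

An $\SSS$-torsor over the function field of a real variety has an equation $x^2+y^2=f$, and it is determined by the Brauer class $(-1,f)$. We write $K=\R(t)$ and use the following facts, due to Tsen and Witt \cite{Wit}.
\begin{itemize}
\item Every element of $\Br(K)$ has the form $(-1,f)$, and depends only on the sign of $f$ on $\R$.
\item A quadratic form over $K$ of rank at least $3$ that is indefinite for almost all $t\in\R$ is isotropic.
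\item Quadratic forms over $K$ are determined by their rank, discriminant and signatures.
\end{itemize}

\subsection{Standard actions}
We call an action $(G,X)$ \emph{standard} if some birational map conjugates $G$ into $\Autz(Z)$, where $Z$ is a real form of a member of $\Ume$. The restriction of a standard action to a subgroup is standard.

\begin{lemma}\label{lem:descent}
Suppose that $G$ contains a split connected reductive group $L$ for which $X$ is spherical, and that all colors of the open $L_\C$-orbit are defined over $\R$. Then $(G,X)$ is standard.
\end{lemma}

\begin{proof}
By Theorem \ref{th:Ume}, $G_\C$ acts regularly on a model $Z\in\Ume$ of $X_\C$, which is an embedding of the open $L_\C$-orbit. Since $L$ is split, $\sigma$ acts trivially on the weight lattice, hence on the invariant valuations. It also fixes the colors. So it preserves the colored fan of $Z$ and extends to $Z$ \cite{Hur}. Being projective, $Z$ descends to $\R$.
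\end{proof}

\begin{lemma}\label{lem:bundles}
An action $(G,X)$ is standard in each of the following cases.
\begin{enumerate}[\rm(a)]
\item $G$ acts regularly on a $\P^2$-bundle $X$ over $\P^1$, or on a bundle $X=\P(\O\oplus L)$ over $\P^2$, $\F_a$ or $\Sph$.
\item $X$ is an $\SSS$-torsor over $\Sph$, on which $G$ acts regularly and commutes with $\SSS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Over $\Sph$ we have $L_\C=\O(b,b)$, so $X_\C\in\Ume$. In the other cases $X$ is a split toric variety, and Lemma \ref{lem:descent} applies to $\Autz(X)$.

(b) The torsor compactifies to a conic bundle $Z$ with $Z_\C=\P(\O\oplus\O(b,-b))$ and $b\geq0$. If $b\neq1$, then $Z_\C\in\Ume$. If $b=1$, then $Z_\C$ is the blow-up of $\P^3$ along two skew lines, and this contraction descends to $\R$.
\end{proof}

\section{The exceptional actions}

Let $\Lambda$ be $\PGL_{2,\R}$ or $\SO_{3,\R}$. Its real structure is conjugation by an antiholomorphic involution $s$ of the sphere $\P^1(\C)$, which is a reflection in the first case and the antipodal map in the second. A finite subgroup $\Gamma\subset\PGL_2(\C)$ is defined over $\R$ exactly when $s$ normalizes it.

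\begin{lemma}\label{lem:twisted}
Let $\Gamma\subset\Lambda$ be finite, with $\Gamma(\C)$ not cyclic. The action of $\Lambda$ on $\Lambda/\Gamma$ is standard or of type {\rm(D)} or {\rm(T)}. Each case listed in {\rm(D)} and {\rm(T)} occurs, for exactly one space up to isomorphism.
\end{lemma}

\begin{proof}
We may assume that $\Gamma^+:=\langle\Gamma,s\rangle$ lies in $\mathrm O(3)$. The real structure on $\PGL_2(\C)/\Gamma$ is $g\Gamma\mapsto sgs\Gamma$. If $s'=csc^{-1}$ is another involution in $s\Gamma$, then left translation by $c$ identifies the two real structures. So $\Lambda/\Gamma$ is determined by $\Gamma^+$ and the isomorphism class of $\Lambda$.

Let $\widetilde\Gamma\subset\SL_2(\C)$ be the preimage of $\Gamma$. The Picard group of $\SL_2(\C)/\widetilde\Gamma$ is the character group of $\widetilde\Gamma$. A $\Gamma$-orbit $\omega\subset\P^1(\C)$ is cut out by a semi-invariant binary form, with some character $\chi_\omega$, and $\sigma\chi_\omega=\chi_{s\omega}$. A dihedral group of order $2n\geq6$ has two orbits $\omega_1,\omega_2$ of length $n$. The tetrahedral group has two orbits $\omega_1,\omega_2$ of length $4$. In both cases $\chi_{\omega_1}$ and $\chi_{\omega_2}$ are distinct and generate the character group. Hence $\Lambda/\Gamma$ is twisted if and only if $s$ exchanges $\omega_1$ and $\omega_2$.

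In Schoenflies' notation, $\Gamma^+$ is $D_{nh}$ or $D_{nd}$ in the dihedral case, and $T_d$ or $T_h$ in the tetrahedral case. The groups that exchange the two orbits are $D_{nd}$ and $T_h$. Both contain reflections. The antipodal map lies in $T_h$, and it lies in $D_{nd}$ if and only if $n$ is odd. This gives the lists (D) and (T).

In the remaining cases we give a real compactification that is a form of a member of $\Ume$. An $s$-stable orbit $\omega$ of length $m$ is a real point of the linear system $|\omega|=\P^m$.
\begin{itemize}
\item If $\Gamma$ is octahedral or icosahedral, take the unique orbit $\omega$ of length $6$ or $12$. The closure of $\Lambda\cdot\omega$ is a form of $Y_5$ or $X_{12}^{\mathrm{MU}}$ \cite{MU}.
\item If $\Gamma$ is tetrahedral and $s\omega_1=\omega_1$, the closure of $\Lambda\cdot\omega_1$ is a smooth quadric in $\P^4$.
\item Let $\Gamma$ be dihedral with $s\omega_1=\omega_1$. If $n=3$, then $\Lambda\cdot\omega_1$ is dense in $\P^3$. If $n\geq4$, let $\omega_0$ be the orbit of length $2$. The closure of $\Lambda\cdot(\omega_0,\omega_1)$ in $\P^2\times\P^n$ is the family of secant lines of the rational normal curve, which is a form of $\mathcal S_{n-1}$.
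\item If $\Gamma=(\Z/2)^2$, its three orbits of length $2$ are pairwise orthogonal points of $\P^2$ for the invariant quadratic form. The involution $s$ preserves a pair $\{a_1,a_2\}$ of them. The orbit of $(a_1,a_2)$ is dense in $\mathcal S_1=\{(a,a')\mid a\perp a'\}$, and $\sigma$ extends to $\mathcal S_1$, possibly exchanging the factors.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{prop:rational}
The threefolds of Definition \ref{def:exc} are rational.
\end{proposition}

\begin{proof}
All of them are smooth and have real points.

(U) The quadric $\{\eta=1\}$ is rational, and it is an $\SSS$-torsor over an open subset of $\Sph$. Its quotient by $C_p$ is the $p$-th power of this torsor. Since $p$ is odd, the two torsors are isomorphic at the generic point.

(D) Let $N$ be the normalizer of the torus containing the cyclic subgroup of order $n$ of $\Gamma$. Then $\Lambda/N$ is the complement of a smooth conic $\{q=0\}$ in $\P^2$, and $\Lambda/\Gamma\to\Lambda/N$ compactifies to a smooth conic bundle. The residue of its Brauer class along $\{q=0\}$ is an \'etale double cover of this conic, so it is constant. As $\Br(\P^2_\R)=\Br(\R)$, the class is $(-1,\pm1)$ or $(-1,\pm q)$. Thus $\Lambda/\Gamma$ is birational to $\{x^2+y^2=\pm1\}\times\A^2$ or to a quadric $\{x^2+y^2=\pm q(u,v,1)\}$. Having dense real points, it is rational.

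(T) Over $\C$, the closure of the orbit of $(\omega_1,\omega_2)$ in $Q_3\times Q_3$ is the graph of the Hessian map, that is, the blow-up of $Q_3$ along a rational normal quartic. The real structure extends to it and exchanges the two factors. We obtain a real Fano threefold of type $\mathsf X_{(4,4)}$ in the notation of \cite{KP}. Such a threefold is rational as soon as it has a rational point \cite[Theorem 1.2(ii)]{KP}.
\end{proof}

\begin{proposition}\label{prop:notstandard}
No exceptional action is standard.
\end{proposition}

\begin{proof}
In every case the derived group has an open orbit $X^\circ$ with $X^\circ_\C=\SL_2/\widetilde\Gamma$, and $\sigma$ acts nontrivially on $\Pic(X^\circ_\C)$. For type (U), this holds because $\widetilde\Gamma=C_p$ and $\sigma$ inverts the characters of $\SSS$.

Suppose that $X^\circ$ is an open orbit in a real form $Z$ of a member of $\Ume$. Since $\Cl(Z_\C)\to\Pic(X_\C^\circ)$ is onto, $\sigma$ acts nontrivially on $\Cl(Z_\C)$. Moreover $Z_\C\neq\mathcal Q_g$, since $\Autz(\mathcal Q_g)$ has no dense orbit. By \cite[Theorems 1.7 and 1.9]{TZ}, the other rational forms are the trivial forms, forms of $Q_3$, $Y_5$, $X_{12}^{\mathrm{MU}}$ and $\mathcal S_b$, and forms of $\P(\O\oplus\O(b,\pm b))$ fibered over $\Sph$. Only for the last ones and for $\mathcal S_1$ can $\sigma$ act nontrivially on the class group.

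The group $\SL_2$ acts on $\mathcal S_1$ through a representation of dimension $3$, and its generic stabilizer is trivial or the quaternion group of order $8$.

Suppose that $\SL_2$ has a dense orbit on $\P(E)$, where $E=\O\oplus\O(b,\pm b)$. The action lifts to $E$, and the stabilizer of a general point of $\P^1\times\P^1$ is a maximal torus. Its weight on the fiber of $\det E$ is $0$ or $\pm2b$. So its two weights on the fiber of $E$ differ by an even number, and $\widetilde\Gamma$ is cyclic of even order.

None of these stabilizers occurs in Definition \ref{def:exc}.
\end{proof}

\section{Groups with a split solvable normal subgroup}

\begin{proposition}\label{prop:split}
If $G$ is not reductive, or has a normal subgroup isomorphic to $\Gm$, then $(G,X)$ is standard.
\end{proposition}

\begin{proof}
Let $U\subset G$ be a normal subgroup that is $\Gm$ or a nonzero vector group. Let $d$ be the dimension of its general orbits, and let $B$ be the rational quotient of $X$ by $U$. Since $U$ is split solvable, $X$ is birational to $B\times\A^d$. So a smooth projective model of $B$ is geometrically rational, of dimension at most $2$, with nonempty connected real locus. It is therefore rational, by Comessatti's theorem. By the two-dimensional classification, we may assume that $B$ is a point, $\P^1$, $\P^2$, $\F_a$ or $\Sph$, that $G$ acts regularly on $B$, and that $X\to B$ is a morphism.

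Remove from $X$ the points where this morphism is not smooth or where the $U$-orbit has dimension less than $d$. If $U=\Gm$, remove also the points with nontrivial stabilizer. Let $B^\circ$ be the interior of the set over which a single $U$-orbit is left. We obtain a $G$-equivariant morphism $X^\circ\to B^\circ$. It is a $\Gm$-torsor, or a torsor under an equivariant vector bundle $V$ that is a quotient of $U\times B^\circ$. Every equivariant vector bundle on $B^\circ$ extends to $B$: take a coherent equivariant extension \cite{Tho} and pass to the double dual.

If $U=\Gm$, it follows that $G$ acts on a bundle $\P(\O\oplus L)$ over $B$. If $d=2$, we extend the bundle of fiberwise affine functions on $X^\circ$, and $G$ acts on a $\P^2$-bundle over $\P^1$. Lemma \ref{lem:bundles} applies in both cases. If $d=3$, then $G$ acts on $X^\circ=\A^3$ by affine maps, so $G\subset\Aut(\P^3)$.

There remains the case where $V$ is a line bundle. Extend it to $B$, and let $\xi\in H^1(B^\circ,V)$ be the class of $X^\circ$. We may replace $V$ by $V(D)$ for any effective divisor $D$ supported on $B\setminus B^\circ$.

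Suppose that $X^\circ$ extends to a $V$-torsor $\overline X$ over $B$. The action of $G$ is an isomorphism, over $G\times B^\circ$, between the two pull-backs of $\overline X$ to $G\times B$. It has poles of bounded order along the boundary. So after replacing $V$ by $V(D)$ with $D$ large, $G$ acts regularly on $\overline X$ and on the $\P^1$-bundle that compactifies it. In particular, Lemma \ref{lem:bundles} applies whenever $\xi=0$. Let $H$ be the image of $G$ in $\Autz(B)$.

\smallskip
\textbf{Case 1: $H$ is solvable.} By Borel's fixed point theorem, $B\setminus B^\circ$ lies in an $H$-stable ample divisor of $B_\C$. After removing this divisor and its conjugate, $B^\circ$ is affine and $\xi=0$.

\smallskip
\textbf{Case 2: $H$ is not solvable and $B$ is $\P^2$, $\F_0$ or $\Sph$.} If $H$ fixes a point of $B_\C$, then $B=\P^2$ and this point is unique, hence real. We blow it up and go to Case 3. Otherwise $B\setminus B^\circ$ is a divisor, possibly empty. Then $B^\circ$ is affine, or is $\P^2$, or is geometrically the product of $\P^1$ with an open subset of $\P^1$. Since $V$ is globally generated on $B^\circ$, we get $H^1(B^\circ,V)=0$.

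\smallskip
\textbf{Case 3: $H$ is not solvable and $B=\F_a$ with $a\geq1$.} Let $\psi\colon\F_a\to\P^1$ be the ruling. Since $G$ maps onto $\Aut(\P^1)$, there is a homomorphism $\SL_{2,\R}\to G$ inducing the usual action on $\P^1$. The orbits of $\SL_2$ on $\F_a$ are two disjoint sections $\{y_0=0\}$ and $\{y_1=0\}$ and their complement $W$. Thus $B\setminus B^\circ$ is a union of these sections, and $H^1(B^\circ,V)=\varinjlim H^1(\F_a,V(D))$. After twisting, we may assume that $V$ has degree $b\geq0$ on the fibers of $\psi$, and that $\xi$ comes from an $\SL_2$-invariant class $\overline\xi\in H^1(\F_a,V)$.

The monomials in $y_0,y_1$ give an equivariant decomposition $\psi_*V=\bigoplus_{j=0}^b\O(m-ja)$. The space $H^1(\P^1,\O(l))$ has nonzero invariants only for $l=-2$, and the corresponding affine bundle is $A=(\P^1\times\P^1)\setminus\{\text{diagonal}\}$. So if $\overline\xi\neq0$, then $\overline X$ is the push-out of $\psi^*A$ along a monomial map $\psi^*\O(-2)\to V$.

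It follows that $\SL_2\times\Gm$ acts on $\overline X$, with $\Gm$ scaling the fibers of $\psi$. The open subset $W\times_{\P^1}A$ is a $\Gm$-torsor over $A$. It is a spherical orbit whose two colors, the preimages of $\{\infty\}\times\P^1$ and $\P^1\times\{\infty\}$, are real. We conclude by applying Lemma \ref{lem:descent} to the connected automorphism group of the $\P^1$-bundle compactifying $\overline X$.
\end{proof}

\section{Reductive groups of dimension at least two}

\begin{proposition}\label{prop:tori}
If $G$ is a torus of dimension at least $2$, then $(G,X)$ is standard.
\end{proposition}

\begin{proof}
A torus of dimension $3$ acts regularly on a form of $(\P^1)^3$ by \cite[Corollary 2.18]{TZ}. By Proposition \ref{prop:split}, we may thus assume that $G=(\SSS)^2$. Then $X$ is given by equations $x_j^2+y_j^2=f_j(t)$ for $j=1,2$. Let $W$ be the group of sign functions on $\P^1(\R)$ generated by $f_1$ and $f_2$. Let $S$ be the set of points where some element of $W$ changes sign.

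If $|S|\leq2$, we may assume that $f_j\in\{\pm1,\pm t\}$. The action $t\mapsto c^2t$ of $\Gm$ then lifts to $X$ and commutes with $G$, so Proposition \ref{prop:split} applies.

Suppose that $|S|\geq3$, and let $f\in K^*$ have its divisor supported on $S$. If a divisorial valuation of $\R(X)$ is odd on $f$, it is odd on $f_1$ or $f_2$. These are sums of two squares in $\R(X)$, so $-1$ is a square in the residue field. Hence $(-1,f)$ is unramified on $X$, and it is constant because $X$ is rational. The kernel of $\Br(K)\to\Br(\R(X))$ is generated by the classes $(-1,f_j)$, so $f$ or $-f$ has its sign in $W$. This gives $2^{|S|}\leq2|W|\leq8$.

Thus $|S|=3$ and $|W|=4$. Since $X$ has real points, all elements of $W$ are positive on one of the three arcs. After changing coordinates on $\P^1$ and on $G$, we have $f_1=t$ and $f_2=1-t$. So $G$ acts linearly on the quadric $x_1^2+y_1^2+x_2^2+y_2^2=1$.
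\end{proof}

\begin{proposition}\label{prop:reductive}
If $G$ is reductive and is not a torus, then $(G,X)$ is standard or is the restriction of an exceptional action.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a normal subgroup of $G$ that is almost simple over $\R$. Then $G$ is generated by $\Lambda$ and a connected group that commutes with $\Lambda$. In Cases 1 to 4, we assume that $\Lambda_\C$ has type $A_1$.

\smallskip
\textbf{Case 1: the general $\Lambda$-orbit is a curve.} The stabilizers are Borel subgroups. So $X$ is $G$-birational to the product of the conic of Borel subgroups with the quotient surface $X/\Lambda$. The conic has real points, and the surface is rational as in the proof of Proposition \ref{prop:split}. Lemma \ref{lem:bundles}(a) applies with $L=\O$.

\smallskip
\textbf{Case 2: the general stabilizer $\Lambda_x$ has dimension $1$ and is not reductive.} The normalizer $N_x$ of $\Lambda_x$ is a Borel subgroup, and $N_x/\Lambda_x$ is canonically isomorphic to $\Gm$. Letting this quotient act on $x$ defines a birational action of $\Gm$ on $X$. It is canonical, so it is defined over $\R$ and commutes with $G$. Proposition \ref{prop:split} applies to $G\cdot\Gm$.

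\smallskip
\textbf{Case 3: $\Lambda_x$ has dimension $1$ and is reductive.} Let $q$ be the Killing form on the Lie algebra $\mathfrak l$ of $\Lambda$. The Lie algebra of $\Lambda_x$ and the quotient map $X\dashrightarrow X/\Lambda=\P^1$ define a $G$-equivariant map
\[
X\dashrightarrow\P(\mathfrak l)\times\P^1
\]
of degree $1$ or $2$. In degree $1$ we apply Lemma \ref{lem:bundles}(a). In degree $2$, the threefold $X$ is birational to $\{q(v)=g(t,1)\}$, where $g$ is a squarefree binary form of even degree. The group $G$ preserves the branch divisor $\{qg=0\}$.
\begin{itemize}
\item If $\deg g\geq4$, then $G=\Lambda$ acts on a real form of $\mathcal Q_g$.
\item If $\deg g=2$, then $G\subset\SO(q)\times\SO(g)$ acts on the quadric $\{q(v)=g(u_0,u_1)\}\subset\P^4$.
\item If $\deg g=0$, then $G$ acts on the product of a smooth quadric surface with $\P^1$.
\end{itemize}

\smallskip
\textbf{Case 4: $\Lambda$ has a dense orbit.} Write it as $\widetilde\Lambda/\widetilde\Gamma$, where $\widetilde\Lambda$ is simply connected and $\widetilde\Gamma$ is the stabilizer of a real point. The birational maps that commute with $\Lambda$ are the right translations by the normalizer $N$ of $\widetilde\Gamma$. So we may enlarge $G$ to the image of $\widetilde\Lambda\times N^\circ$.

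If $\widetilde\Gamma(\C)$ is not cyclic, then $G=\Lambda$ and Lemma \ref{lem:twisted} applies. If $\widetilde\Gamma\subset\{\pm1\}$, view $\widetilde\Lambda$ as the norm one group of a quaternion algebra. Then $G$ acts linearly on a smooth quadric or on $\P^3$.

Suppose that $\widetilde\Gamma(\C)$ is cyclic of order $p\geq3$, so that $N^\circ$ is a torus. If it is split, we use Proposition \ref{prop:split}. Otherwise $\widetilde\Lambda=\SU(\eta)$ with $\eta=|z|^2\pm|w|^2$, and $N^\circ$ is the diagonal torus. Taking the first column identifies the action with that of $\mathrm U(\eta)/C_p$ on $\{\eta=1\}/C_p$. For odd $p$, this is type (U). For $p=2b$, put
\[
M=\{u\in\Res(\Gm)\mid u^b=\overline u^b\},\qquad Y=\Res(\A^2\setminus0)/M .
\]
Then $Y$ is an $\SSS$-torsor over $\Sph$ on which $\mathrm U(\eta)$ acts. The group $M$ multiplies $\eta$ by the character $u\overline u$, which is geometrically surjective with kernel $C_p$. So $\{\eta=1\}/C_p\to Y$ is an open immersion, and Lemma \ref{lem:bundles}(b) applies.

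\smallskip
\textbf{Case 5: $\Lambda_\C$ has two factors $\Lambda_1,\Lambda_2$ of type $A_1$.} They are exchanged by $\sigma$, so their general orbits have the same dimension $d$.

If $d=1$, then $G$ acts on $\Sph\times\P^1$, as in Case 1. If $d=3$, then $\Lambda_2$ acts by right translations on the open $\Lambda_1$-orbit. This orbit is therefore $\SL_2$ or $\PGL_2$, and $G=\Lambda$. The orbit has a unique normal $G_\C$-equivariant compactification, namely $Q_3$ or $\P^3$, and $\sigma$ extends to it.

Let $d=2$. If the general stabilizer in $\Lambda_1$ were reductive, the map of Case 3 would show that the orbits of $\Lambda_2$ have dimension at most $1$. So the general stabilizer in $\Lambda_\C$ contains a maximal unipotent subgroup, and it is not a Borel subgroup. Hence $\Lambda$ has an open orbit, which is a torsor over $\Sph$ under a one-dimensional torus $T$, and $G\subset\Lambda\cdot T$. We apply Proposition \ref{prop:split} if $T=\Gm$, and Lemma \ref{lem:bundles}(b) if $T=\SSS$.

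\smallskip
\textbf{Case 6: $\Lambda_\C$ has a simple factor of rank at least $2$.} A nontrivial homogeneous space of dimension at most $3$ under such a group is $\P^3$, $Q_3$, $\mathcal S_1$, $\P^2$, or a $\Gm$-torsor over $\P^2$ in type $A_2$. The connected centralizer of this factor in $\Bir(X_\C)$ is accordingly trivial, $\PGL_2$ or $\Gm$. So $\Lambda_\C$ is almost simple. In the first three cases, the open orbit is itself a form of a member of $\Ume$. If the general orbit is $\P^2$, then $G$ acts on $\P^2\times\P^1$, as in Case 1. In the last case there is a canonical action of $\Gm$, as in Case 2.
\end{proof}

\section{Atoms of conic bundles with a circle action}

\subsection{The conic bundles}\label{ss:models}
Let $B$ be a smooth projective geometrically rational real surface, and let $f\in\R(B)^*$. Let $\Delta$ be the sum of the geometrically irreducible real curves along which $f$ has odd order. This is the ramification curve of the class $(-1,f)$. We can write $\operatorname{div}(f)=\Delta-N-\sigma N$ for some divisor $N$ on $B_\C$. In particular,
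\begin{equation}\label{eq:even}
\Delta\cdot C=2N\cdot C\quad\text{for every real curve $C$.}
\end{equation}

We call $B$ a \emph{good model} if $\Delta$ is smooth. To obtain one, give $\operatorname{div}(f)$ simple normal crossings and then blow up the singular points of $\Delta$. Over a good model, the equation
\[
xy=fz^2,\qquad x\in\O(N),\quad y\in\O(\sigma N),\quad z\in\O,
\]
with $\sigma$ exchanging $x$ and $y$, defines a smooth real conic bundle $\pi\colon X\to B$. It is an equivariant compactification of the $\SSS$-torsor of class $(-1,f)$.

Over $\C$ we have $\pi^*\Delta=D_++D_-$, where $D_+=\{y=0\}$ and $D_-=\{x=0\}$ over $\Delta$. These are $\P^1$-bundles $p_\pm\colon D_\pm\to\Delta$, exchanged by $\sigma$. We denote their inclusions by $j_\pm$ and their fibers by $\ell_\pm$. Contracting $D_+$ presents $X_\C$ as the blow-up of a $\P^1$-bundle over $B_\C$ along a copy of $\Delta$. The divisor $\{z=0\}$ consists of two disjoint sections $S_\pm$, with $S_\pm$ disjoint from $D_\mp$. Its class is
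\[
h:=-K_{X/B}=S_++S_- .
\]

A \emph{contracted model} is a surface $B'$ obtained from a good model by contracting components $E_1,\dots,E_k$ of $\Delta$ of genus $0$ and self-intersection $-2$. We allow $k=0$. We write $\Delta'$ for the rest of $\Delta$, and $\rho^+$ and $\rho^-$ for the ranks of the invariant and anti-invariant parts of $\Cl(B'_\C)$. The aim of this section is the following result.

\begin{proposition}\label{prop:quantum}
Suppose that $X$ is rational over $\R$, and let $B'$ be a contracted model.
\begin{enumerate}[\rm(a)]
\item The divisor $K_{B'}+\frac12\Delta'$ is not nef.
\item Suppose that $\Delta'$ has $c\leq1$ components. Put $\varepsilon=1$ if $\Delta'$ is a curve of positive genus, and $\varepsilon=0$ otherwise. Then
\[
\rho^-+k+2c+2\varepsilon\leq\rho^++2 .
\]
\end{enumerate}
\end{proposition}

\subsection{Atoms over the real numbers}
Let $Y$ be a closed point, a smooth projective curve (not necessarily geometrically connected), or a smooth projective geometrically rational threefold over $\R$. The even part of $H=H^*(Y(\C),\Q)$ is spanned by algebraic cycles. So $H=H^+\oplus H^-\oplus H^{\mathrm{odd}}$, where $H^\pm$ are the eigenspaces for the action of $\sigma$ on cycles.

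Consider the big quantum product $\star$ with a formal parameter $\tau\in H^+$. The Novikov variables $Q^\beta$ record only the degrees of $\beta$ on real divisors. By the divisor and unit axioms, we may take $\tau=\sum\tau_aa$, where $a$ runs over a homogeneous basis of the part of $H^+$ of degree at least $4$. Let $\mathbb K$ be an algebraic closure of the fraction field of the coefficient ring. Then $H^+_{\mathbb K}$ is a commutative algebra, over which $H^-_{\mathbb K}$ and $H^{\mathrm{odd}}_{\mathbb K}$ are modules. The Euler class is
\[
\Eu=c_1(Y)+\sum\bigl(1-\tfrac12\deg a\bigr)\tau_aa .
\]
An \emph{atom} is a generalized eigenspace of $\Eu\,\star$ on $H_{\mathbb K}$. Its \emph{type} $(r_+,r_-,r_{\mathrm{odd}})$ lists the dimensions of its three parts.

The next statement is the blow-up formula for motivated atoms over $\R$, of which we keep only the dimensions.

\begin{theorem}[{\cite{Iri}, \cite[Sections 4 and 5]{KKPY}}]\label{th:atoms}
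Let $\widetilde Y$ be the blow-up of $Y$ along a smooth real center $Z$ of codimension $r$. The multiset of the types of the atoms of $\widetilde Y$ is the union of that of $Y$ and of $r-1$ copies of that of $Z$.
\end{theorem}

\begin{corollary}\label{cor:types}
Let $Y$ be a smooth projective threefold that is rational over $\R$. Every atom of $Y$ has type
\[
(1,0,0),\quad(1,1,0),\quad(2,0,2g)\quad\text{or}\quad(2,2,4g),\qquad g\geq1 .
\]
If the intermediate Jacobian of $Y_\C$ is the Jacobian of a connected curve of genus $g\geq1$, then $Y$ has an atom of type $(2,0,2g)$.
\end{corollary}

\begin{proof}
The atoms of $\P^3$, of points and of curves of genus $0$ have the first two types. A real curve of genus $g\geq1$ has a single atom, of the third type. A pair of conjugate curves of genus $g\geq1$ has a single atom, of the fourth type. The first claim now follows from Theorem \ref{th:atoms} and weak factorization over $\R$ \cite{AKMW}.

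Count the atoms of the third type once and those of the fourth type twice. Under a blow-up, this count changes in the same way as the number of indecomposable principally polarized factors of the intermediate Jacobian of $Y_\C$. Both numbers vanish for $\P^3$, so they agree for $Y$. This gives the second claim.
\end{proof}

For a basis element $a\in H^+$ of degree at least $4$, put $\partial_a=\partial/\partial\tau_a$. For a divisor class $a\in H^+$, put $\partial_aQ^\beta=(a\cdot\beta)Q^\beta$. Flatness of the quantum connection says that $\partial_a(\Eu\,\star)-a\,\star$ is, up to sign, the commutator of $a\,\star$ with the grading operator. Let $e\in H^+_{\mathbb K}$ be an idempotent. The derivative of the projector $e\,\star$ has zero diagonal blocks, so taking traces on $H^+_{\mathbb K}$ gives
\begin{equation}\label{eq:trace}
\partial_a\Tr(e\star\Eu^{j})=j\Tr(e\star\Eu^{j-1}\star a).
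\end{equation}
In particular, every character $\chi$ of $H^+_{\mathbb K}$ satisfies $\partial_a\chi(\Eu)=\chi(a)$, so it is determined by $\chi(\Eu)$. Hence $e\star H_{\mathbb K}$ is a sum of atoms for every idempotent $e$.

\subsection{Proof of Proposition \ref{prop:quantum}}
We omit $\pi^*$ from the notation and write $\pt$ for the class of a fiber of $\pi$. By the description of $X_\C$ as a blow-up, there is an orthogonal decomposition $H=M\oplus P$, where
\[
M=H^*(B)\oplus h\,H^*(B),\qquad P=\{w_\gamma:=j_{+*}p_+^*\gamma-j_{-*}p_-^*\gamma\mid\gamma\in H^*(\Delta)\}.
\]
The components of $\Delta$ are geometrically irreducible, so the even part of $P$ is anti-invariant. Hence $H^+=H^*(B)^+\oplus h\,H^*(B)^+$.

\smallskip
\textbf{Step 1: the coefficients.} The monomial $Q^\beta$ is determined by $b=\pi_*\beta$ and $c_1(X)\cdot\beta$. Write $Q^\beta=Q^bq^{c_1(X)\cdot\beta}$. By the dimension axiom, $q$ is removed by rescaling the basis of $H$ and the variables $\tau_a$. So we set $q=1$.

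Put $Q_i=Q^{E_i}$, and let $F$ be an algebraic closure of the fraction field of $\Q[[Q_1,\dots,Q_k]]$. Write $b=b'+\sum x_iE_i$, with $b'$ orthogonal to the $E_i$. We identify $b'$ with an effective class on $B'$. Write also $\tau=u\pt+\tau'$, separating the coordinate of $\pt$ from the others.

For fixed $b'$, the curves of class $b'$ on $B'$ form a bounded family. So the $x_i$ are bounded below, and these curves pass through a bounded number of general points. The second fact bounds the number of insertions of $\pt$ in a nonzero invariant. The structure constants therefore lie in the domain
\[
R=F[u][[Q^{b'},\tau']].
\]
Let $\mathfrak m\subset R$ be the ideal of series without constant term. Idempotents lift uniquely from $R/\mathfrak m=F[u]$ to $R$. The types of the atoms can be computed over an algebraic closure of the fraction field of $R$.

Modulo $\mathfrak m$, only curves contracted by $X\to B'$ contribute. For such curves, a class that comes from $B'$ gives an insertion that is pulled back under the map forgetting its marking. So modulo $\mathfrak m$ the product does not depend on $u$, and classes from $B'$ act by cup product. If we also set all $Q_i$ to $0$, the same holds for classes from $B$.

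\smallskip
\textbf{Step 2: curves in the fibers of $\pi$.} We work modulo $\mathfrak m$ and set all $Q_i$ to $0$. The normal bundles of $S_\pm$ are $\O(-N)$ and $\O(-\sigma N)$, so $\pi_*(h^2)=-\Delta$. Hence $h^2=-\frac12\Delta h+\alpha\pt$ for some $\alpha\in\Q$.

The curves $\ell_\pm$ are unobstructed, have degree $1$ on $h$, and sweep out $D_++D_-$. They contribute $\Delta$ to $h\star h$. One fiber passes through a general point, and it has degree $2$ on $h$, which contributes $4$. Higher degrees contribute nothing for dimension reasons. Thus
\begin{equation}\label{eq:relation}
(h-2)\star\bigl(h+2+\tfrac12\Delta\bigr)=\alpha\pt .
\end{equation}
So $M$ is a product of two copies of $H^*(B)$. Let $e_0\in H^+$ be the idempotent of the copy on which $h$ has eigenvalue $-2$. Since $c_1(X)=h-K_B$, equation \eqref{eq:relation} gives
\begin{equation}\label{eq:c1}
e_0\star c_1(X)=e_0\star\bigl(-2-(K_B+\tfrac12\Delta)-\tfrac\alpha4\pt\bigr).
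\end{equation}

The subspace $P=M^\perp$ is an $M$-module. Since $p_{\pm*}j_\pm^*w_\gamma=\mp2\gamma$, the curves $\ell_\pm$ contribute $-2w_\gamma$ to $h\star w_\gamma$. Curves of higher degree could contribute only through a pairing between two classes of $P\cap H^4$. Such classes can be represented in different fibers, so this pairing is zero. Therefore $h\star w_\gamma=hw_\gamma-2w_\gamma$, and $P\subset e_0\star H$.

If $\Delta'$ has $c$ components, we conclude that $e_0\star H$ contains $H^{\mathrm{odd}}$ and has
\begin{equation}\label{eq:ranks}
r_+=\rho^++k+2,\qquad r_-=\rho^-+2(c+k).
\end{equation}

\smallskip
\textbf{Step 3: curves over the $E_i$.} We still work modulo $\mathfrak m$. Lift $e_0$ to an idempotent $e$ over $\Q[[Q_1,\dots,Q_k]]$. Let $\mathfrak n$ be the span of the elements $e\star a$, with $a\in H^*(B')^+$ of positive degree, and put $\epsilon_i=e\star E_i$. The algebra $A=e\star H^+$ is spanned freely by $e$, a basis of $\mathfrak n$, and the $\epsilon_i$. The ideal $\mathfrak n$ is nilpotent and $\mathfrak n\star\epsilon_i=0$. For $i\neq j$ we have $\epsilon_i\star\epsilon_j=0$, since a connected curve contracted in $B'$ misses $\pi^{-1}(E_i)$ or $\pi^{-1}(E_j)$.

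We claim that $\epsilon_i$ is not nilpotent. Set $Q_j=0$ for $j\neq i$ and drop the index $i$. By \eqref{eq:even}, $N\cdot E=-1$. So the two components $D^E_\pm$ of $\pi^{-1}(E)$ are copies of $\F_1$, glued along their exceptional curve $\Sigma$. The curve $\Sigma$ has normal bundle $\O(-1)^{\oplus2}$ in $X$.

A stable map of degree $1$ over $E$ has class $\Sigma+m_+\ell_++m_-\ell_-$. It contributes to $E\star E$ the factor $(E\cdot E)^2Q=4Q$ times a cycle of dimension $m_++m_-+1$ supported on $\pi^{-1}(E)$. Only three classes can contribute.
\begin{itemize}
\item The class $\Sigma$ gives the cycle $\Sigma$.
\item The stable maps of class $\Sigma+\ell_\pm$ are the members of the net $|\Sigma+\ell_\pm|$ on $D_\pm^E$. The normal bundle of $D^E_\pm$ is $\mathcal N=\O(-\Sigma-2\ell_\pm)$. Every member $C$ of the net has $H^0(C,\mathcal N)=0$, and the spaces $H^1(C,\mathcal N)$ form the obstruction line bundle. Since $\chi(\F_1,\mathcal N)=0$, this line bundle has Euler characteristic $0$ on a general pencil, hence degree $-1$. The resulting cycle is $-D^E_\pm$.
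\end{itemize}
We obtain
\[
E\star E=-2\pt+4Q(\Sigma-E)+O(Q^2).
\]

Divide $A$ by the ideal spanned by $\mathfrak n$ and the $\epsilon_j$ with $j\neq i$. The quotient has basis $e,\epsilon$. In cohomology $hE=2\Sigma+\pt$, so Step 2 gives $e\star\Sigma=-\epsilon+O(Q)$ in the quotient. Hence $\epsilon\star\epsilon=-8Q\epsilon+O(Q^2)$. The trace of $\epsilon$ on the quotient is nonzero, which proves the claim.

Over $F$, each $\epsilon_i$ is thus a unit in some local factor of $A$. These factors are different for different $i$, and $\mathfrak n$ vanishes on them. Let $e'$ be the idempotent of the product of the factors in which no $\epsilon_i$ is a unit. This product contains $e'$ and $\mathfrak n$, so it has dimension at least $\rho^++2$. Since $\dim A=\rho^++2+k$, we get
\[
A\otimes F=F^k\times\bigl(H^*(B')^+\otimes F\bigr),
\]
and $e'$ is the unit of the last factor. We lift all these idempotents to $R$.

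\smallskip
\textbf{Step 4: proof of (b).} Each of the first $k$ factors gives an atom with $r_+=1$. By Corollary \ref{cor:types}, it has $r_-\leq1$ and $r_{\mathrm{odd}}=0$. By \eqref{eq:ranks}, the sum of atoms $e'\star H$ contains $H^{\mathrm{odd}}$ and has
\[
r_+=\rho^++2,\qquad r_-\geq\rho^-+2c+k .
\]
All its atoms satisfy $r_-\leq r_+$. If $\varepsilon=1$, the intermediate Jacobian of $X_\C$ is the Jacobian of $\Delta'$, so one of these atoms has $r_+-r_-=2$. This proves (b).

\smallskip
\textbf{Step 5: proof of (a).} Put $\kappa=-(K_{B'}+\frac12\Delta')$, and let $T_1,\dots,T_{\rho^+}$ be a basis of $H^2(B')^+$. There are unique $\lambda,v_0,v_l\in R$ with
\[
e'\star\Eu=e'\star\Bigl(\lambda+\sum_l v_lT_l+v_0\pt\Bigr).
\]
We claim that
\begin{equation}\label{eq:linear}
\sum_l v_lT_l\equiv\kappa,\qquad v_0\equiv u_0-u\pmod{\mathfrak m},\qquad\text{for some }u_0\in F.
\end{equation}
The second congruence holds because $\Eu\equiv c_1(X)-u\pt$ and the product modulo $\mathfrak m$ does not depend on $u$. For the first, consider the ideal generated by the $T_l$ modulo $\mathfrak m$. Its classes can be represented away from the surfaces $\pi^{-1}(E_i)$, so the action of $H^+$ on it does not involve the $Q_i$. Hence $e$ and $e'$ act on it as $e_0$ does. Multiplying \eqref{eq:c1} by $T_l$ gives
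\[
e'\star c_1(X)\star T_l\equiv e'\star\bigl(-2T_l+(\kappa\cdot T_l)\pt\bigr),
\]
and \eqref{eq:linear} follows.

Consider the derivation $\delta=\sum_l v_l\partial_{T_l}+v_0\partial_u$ of $R$. Put
\[
\nu=\frac{\Tr(e'\star\Eu)}{\rho^++2},\qquad P_j=\Tr\bigl(e'\star(\Eu-\nu)^j\bigr)\quad(j\geq1).
\]
By \eqref{eq:trace}, we have $\delta\Tr(e'\star\Eu^j)=j\Tr(e'\star\Eu^{j-1}\star(\Eu-\lambda))$. Hence $\delta\nu=\nu-\lambda$ and $\delta P_j=jP_j$.

Suppose that $-\kappa$ is nef and that $P_j\neq0$. Grade $R$ by the degree of $b'$ on an ample divisor plus the degree in $\tau'$. Let $g(u)Q^{b'}\tau'^I$ be a nonzero term of $P_j$ of lowest degree. By \eqref{eq:linear},
\[
(\kappa\cdot b')\,g+(u_0-u)\,\frac{dg}{du}=jg .
\]
The leading coefficients give $j=\kappa\cdot b'-\deg g\leq0$, which is absurd. So all $P_j$ vanish, and $e'\star H$ is a single atom with $r_+=\rho^++2\geq3$. This contradicts Corollary \ref{cor:types} and proves (a).\qed

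\section{Extending circle actions}

We keep the notation of Section \ref{ss:models}. We say that the circle \emph{extends} if it lies in a connected algebraic subgroup of $\Bir(X)$ of dimension at least $2$.

\subsection{Minimal models of the base}
The next lemma is a real analogue of the MMP for Brauer pairs of Chan--Ingalls \cite{CI}.

\begin{lemma}\label{lem:MMP}
There is a contracted model $B'$ for which one of the following holds.
\begin{enumerate}[\rm(a)]
\item $K_{B'}+\frac12\Delta'$ is nef.
\item $\rho^+=1$.
\item $\rho^+=2$, and $B'$ is fibered over a curve, with general fiber $\Phi$ of genus $0$ and $\Delta'\cdot\Phi\in\{0,2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from a good model and run the MMP over $\R$ for the pair $(B',\frac12\Delta')$, which has canonical singularities. We check that contracting an extremal curve $C$ gives a contracted model again.

Suppose that $C$ is not a component of $\Delta'$. Then every divisor over the image of $C$ has positive discrepancy for the new pair. So the new surface is smooth at these points, and the image of $\Delta'$ has multiplicity at most $1$ there.

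Suppose that $C$ is a component of $\Delta'$, of genus $g$. Then $C^2<0$ and $2g-2-\frac12C^2<0$. So $g=0$ and $C^2\geq-3$. By \eqref{eq:even}, $C^2=\Delta\cdot C$ is even, hence $C^2=-2$.

If the program ends with a fibration over a curve, then $\Delta'\cdot\Phi<4$, and this number is even by \eqref{eq:even}.
\end{proof}

\subsection{Rational ramification curves}
\begin{lemma}\label{lem:lift}
The circle extends in each of the following cases.
\begin{enumerate}[\rm(a)]
\item $\Autz(B,\Delta)$ is nontrivial for some good model $B$.
\item For some contracted model, $\Delta'$ is irreducible of genus $0$ and $0<\Delta'^2\leq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Over $\C$, an element of $\Autz(B,\Delta)$ preserves the classes of $N$ and $\sigma N$, and it preserves the section $f$ up to a scalar. So it lifts to $X_\C$, and $\dim\Autz(X)\geq2$.

(b) The system $|\Delta'|$ on $B$ is free, of dimension $\Delta'^2+1\leq5$. It maps $B$ birationally onto a surface of minimal degree, and $\Delta'$ onto a smooth hyperplane section. This map factors through the minimal resolution $B_0$ of its image, which is geometrically $\P^2$ or a Hirzebruch surface. The $E_i$ are disjoint from $\Delta'$, so each of them is contracted in $B_0$ or maps to its negative curve. Thus $B_0$ is a good model. Since $\dim\Aut(B_0)\geq6$, the stabilizer of its ramification curve has positive dimension, and (a) applies.
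\end{proof}

\subsection{Bisections of positive genus}
We use the following result of Benoist--Wittenberg \cite[Theorem 3.11]{BW23}. Let $X$ be a smooth projective threefold that is rational over $\R$. Suppose that its intermediate Jacobian is isomorphic, as a real principally polarized abelian variety, to $\Pic^0_D$ for a smooth projective geometrically connected curve $D$ of genus at least $2$. Then the torsor attached to any Galois-invariant algebraic class of curves on $X_\C$ is isomorphic to some $\Pic^d_D$. In particular, if $D(\R)\neq\varnothing$, every such class contains a $\sigma$-invariant element of $\CH^2(X_\C)$.

\begin{proposition}\label{prop:hyper}
Suppose that $B$ is a $\P^1$-bundle over $\P^1$ and that $\Delta$ is a smooth irreducible bisection of genus $g\geq1$. If $X$ is rational over $\R$, then the circle extends.
\end{proposition}

\begin{proof}
Choose a binary quadratic form $q$ over $K$ that cuts out $\Delta$ on the generic fiber $\P^1_K$. The class $(-1,f)-(-1,q(z,1))$ is unramified on $\P^1_K$, so it comes from $\Br(K)$. After scaling $q$, the threefold $X$ is equivariantly birational to the quadric fibration
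\[
x^2+y^2=q(z_0,z_1).
\]

If $q$ is negative definite on no real interval, it represents $1$ by Witt's theorem. If it is positive definite on no real interval, it represents $-1$. In these cases $X$ is birational to $\{x^2+y^2\mp z^2=a(t)\}$ for some $a\in K^*$, and the circle lies in $\SO(2,1)$ or $\SO(3)$.

So assume that both signs occur. The real branch points of $\Delta\to\P^1$ cut $\P^1(\R)$ into arcs on which $q$ is alternately definite and indefinite. The value of $(-1,f)$ is locally constant on $B(\R)\setminus\Delta(\R)$, and it changes across $\Delta(\R)$. In particular, the sign of $q$ is constant on each definite arc. There are therefore at least four real branch points, and some indefinite arc $I$ lies between a positive arc and a negative arc.

\smallskip
\textbf{Case 1: $g=1$.} We may assume that the branch points are $0<1<\lambda<\infty$, with $q$ negative on $(-\infty,0)$ and positive on $(1,\lambda)$. Comparing discriminants and signatures gives $q\simeq\langle t(\lambda-t),\,t-1\rangle$. So $X$ is birational to $\{x^2+y^2=t(\lambda-t)+(t-1)z^2\}$. With $t'=t-\frac12(\lambda+z^2)$, this equation becomes
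\[
x^2+y^2+t'^2=\tfrac14(\lambda+z^2)^2-z^2,
\]
and the circle lies in $\SO(3)$.

\smallskip
\textbf{Case 2: $g\geq2$.} We show that this case cannot occur. The map $j_{+*}p_+^*$ identifies the Jacobian of $\Delta_\C$ with the intermediate Jacobian of $X_\C$. On $\Pic^0(\Delta_\C)$ we have $j_{-*}p_-^*=-j_{+*}p_+^*$, because $B_\C$ is rational. Hence the intermediate Jacobian of $X$ is $\Pic^0_D$, where $D$ is the twist of $\Delta$ by its hyperelliptic involution. The real branch points give real points of $D$.

Let $M\subset B$ be a real section transverse to $\Delta$, and write $M\cdot\Delta=2m$. The $1$-cycle $S_+\cdot\pi^*M+m\ell_+$ has degree $0$ on $D_+-D_-$, which spans the anti-invariant part of $H^2(X(\C),\Q)$. So its homology class is $\sigma$-invariant. On $X_\C$, algebraic and numerical equivalence of curves agree. By the result recalled above, this class contains a $\sigma$-invariant element $\gamma\in\CH^2(X_\C)$.

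Put $\mathfrak d=p_{+*}j_+^*\gamma\in\Pic(\Delta_\C)$. Then $p_{-*}j_-^*\gamma=\sigma\mathfrak d$. Since $\pi_*\gamma=M$, we get
\[
M|_\Delta\sim\mathfrak d+\sigma\mathfrak d .
\]
Both sides are real divisors, so they are linearly equivalent over $\R$. Hence $M$ meets each component of $\Delta(\R)$ in an even number of points. But the value of $(-1,f)$ along $M(\R)$ is different on the two sides of $I$. So $M$ meets the oval of $\Delta(\R)$ lying over $I$ in an odd number of points, a contradiction.
\end{proof}

\section{Proofs of our main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:circle}]
A faithful action of $\SSS$ is generically free, and the quotient surface is unirational over $\R$. So we are in the situation of Section \ref{ss:models}, with $X$ rational and $B(\R)\neq\varnothing$. Take $B'$ as in Lemma \ref{lem:MMP}. Case (a) of that lemma is excluded by Proposition \ref{prop:quantum}(a).

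\smallskip
\textbf{Case 1: $\rho^+=1$.} Any two real curves on $B'$ meet, so $\Delta'$ has $c\leq1$ components. Proposition \ref{prop:quantum}(b) gives $\rho^-+k+2c+2\varepsilon\leq3$.

If $c=0$, then $B_\C$ has Picard rank at most $4$, so $h^0(T_B)\geq2K_B^2-10\geq2$. The group $\Autz(B)$ preserves each $E_i$, and Lemma \ref{lem:lift}(a) applies.

If $c=1$, then $\Delta'$ has genus $0$ and $\rho^-+k\leq1$. So $B'_\C$ is the plane, the quadric cone, or a smooth quadric whose rulings are exchanged by $\sigma$. In the first case $\Delta'$ has degree at most $2$, and in the others it is a hyperplane section. Lemma \ref{lem:lift}(b) applies.

\smallskip
In the remaining cases $\rho^+=2$ and $B'$ is fibered over $\P^1$, with generic fiber a conic $B_K$.

\smallskip
\textbf{Case 2: $\Delta'\cdot\Phi=0$.} The class $(-1,f)$ is unramified on $B_K$, so it comes from $\Br(K)$ and equals $(-1,f_1)$ for some $f_1\in K^*$. The conic $B_K$ has an equation $x'^2+y'^2=f_2$ with $f_2\in K^*$. Hence $X$ is birational to $\{x^2+y^2=f_1(t),\ x'^2+y'^2=f_2(t)\}$, on which $(\SSS)^2$ acts.

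\smallskip
\textbf{Case 3: $\Delta'$ contains two sections.} Then $B_K=\P^1_K$, with a coordinate $z$ whose zero and pole are these sections. As before, $(-1,f)=(-1,f_1z)$ for some $f_1\in K^*$. The group $\Gm$ acts on $\{x^2+y^2=f_1(t)z\}$ with weights $(1,1,2)$ on $(x,y,z)$, and it commutes with the circle.

\smallskip
\textbf{Case 4: $\Delta'$ contains an irreducible bisection.} Since $\rho^+=2$, every real curve contained in a fiber meets this bisection. So $\Delta'$ is irreducible. Put $r=\rho^-+k$, so that $K_{B'}^2=8-r$. Proposition \ref{prop:quantum}(b) gives $r+2\varepsilon\leq2$.

Suppose that $\Delta'$ has genus $0$. The class $K_{B'}+\Delta'$ is a multiple of $\Phi$, and adjunction shows that it equals $-\Phi$. Hence $\Delta'^2=4-r\in\{2,3,4\}$, and Lemma \ref{lem:lift}(b) applies.

Suppose that $\Delta'$ has positive genus. Then $r=0$, so $B=B'$ is a smooth conic fibration over $\P^1$. It has a real point and $\Br(\P^1_\R)=\Br(\R)$, so it is a $\P^1$-bundle. Proposition \ref{prop:hyper} applies.
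\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $G$ be a nontrivial connected algebraic subgroup of $\Bir(\P^3_\R)$. If $G\simeq\SSS$, we first enlarge it using Theorem \ref{th:circle}. Then one of Propositions \ref{prop:split}, \ref{prop:tori} and \ref{prop:reductive} applies. So $G$ is conjugate to a subgroup of a group in $(i)$ or $(ii)$. The groups in $(i)$ are maximal, because their complexifications are.

By Proposition \ref{prop:rational}, each exceptional action defines a subgroup $G$ of $\Bir(\P^3_\R)$. Let $G'$ be a connected algebraic subgroup containing $G$. After enlarging $G'$, we may assume that it is conjugate to a group in $(i)$ or $(ii)$. Proposition \ref{prop:notstandard} rules out $(i)$. So $G$ and $G'$ are both exceptional, and they have the same derived group. An exceptional group has dimension $4$ if the generic stabilizer of its derived group is cyclic, and dimension $3$ otherwise. Hence $G=G'$, and $G$ is maximal.

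Finally, an exceptional action is determined by the real form of its derived group and by the generic stabilizer of that group over $\C$. So distinct exceptional actions are not conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the proof of Lemma \ref{lem:twisted}, the complexification of an action of type (D) with $n\geq4$ is $\Autz(\mathcal S_{n-1})\simeq\PGL_{2,\C}$, which is maximal. For $n=3$ it is strictly contained in $\Aut(\P^3_\C)$. For type (T) it is strictly contained in $\Aut(Q_3)$.

For type (U), the complexified threefold is the quotient of $\{(v,v')\in\C^2\times\C^2\mid\det(v,v')=1\}$ by the group $\{(u,u^{-1})\mid u^p=1\}$. It is an open subset of
\[
(\C^2\setminus0)^2/\{(u,u')\mid u=u'^{\,p-1}\}.
\]
The group $\GL_2\times\GL_2$ acts on this variety through a group of dimension $7$ that contains $G_\C$. This proves $(i)$.

Every group in Theorem \ref{th:main} has a nontrivial semisimple part, which proves $(ii)$.
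\end{proof}

\end{document}
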